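\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,sectsty,palatino}
\def\mf#1{\mathfrak{#1}}
\def\mc#1{\mathcal{#1}}
\def\tx#1{\mathrm{#1}}
\def\tr{\tx{tr}\,}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\hat{\widehat}
\def\tilde{\widetilde}
\def\Lift{\tx{Lift}\,}
\def\Sha{\tx{Sha}}
\def\phi{\varphi}
\def\pf{\noindent\textbf{Proof: }}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\sectionfont{\centering\scshape\normalsize}
\subsectionfont{\bfseries\normalsize}
\numberwithin{equation}{section}

\begin{document}

\begin{center}\large\scshape Endoscopic character identities for Genestier--Lafforgue $L$-packets\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

We prove that the local Langlands parameters of Genestier and Lafforgue are functorial for endoscopy. The result covers every connected reductive group over a local function field, with no restriction on the characteristic or on ramification. For the depth-zero packets of DeBacker and Reeder, Kaletha \cite{Kal11} showed that the endoscopic lift of a stable character is a combination of the characters in the packet predicted by functoriality. His proof and its later extensions start from an explicit construction of the representations, and no such construction is known in general when $p$ is small. The parameters of \cite{GL} exist for all $p$, but they are defined through the cohomology of shtukas, and their definition says nothing about characters.

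Let $F$ be a local field of characteristic $p>0$ and $G$ a connected reductive $F$-group. Write $\phi_\pi$ for the semi-simple parameter of an irreducible representation $\pi$ of $G(F)$, and $\Pi_G(\phi)$ for the set of $\pi$ with $\phi_\pi=\phi$. Let $H$ be an elliptic endoscopic group with an $L$-embedding $\eta:{^LH}\to{^LG}$, let $\phi^H$ be a parameter for $H$, and put $\phi=\eta\circ\phi^H$. We show that on the elliptic set the Langlands--Shelstad lift of a stable combination $\theta^H$ of characters from $\Pi_H(\phi^H)$ has the form
\[ \Lift\theta^H=\sum_{\pi\in\Pi_G(\phi)}a_\pi\theta_\pi . \]
When $\phi$ is elliptic, which is the case of supercuspidal packets, the identity holds on the whole strongly regular set. Conversely, if the derived group of $G$ is simply connected, such lifts span all elliptic characters of $\Pi_G(\phi)$. The underlying statement is that transfer commutes with \emph{all} excursion operators on functions supported on the regular elliptic set. For these functions, this is Haines' conjecture on the stable Bernstein center \cite{Hai14}.

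We should say what is not proved. We do not treat $p$-adic fields. We do not identify the numbers $a_\pi$ with traces of representations of the centralizer of $\phi$. We also do not prove that $\Pi_G(\phi)$ is finite, so the sum above is taken in the sense of $L^2$ or of distributions. It is a finite sum whenever the packet is finite, for instance when $G$ is tame and $p$ does not divide the order of the Weyl group \cite{CF26}.

The proof is global. A comparison of trace formulas and Chebotarev's theorem show that $\phi_\pi(w)$ and $\eta\phi^H(w)$ are conjugate for each single $w\in W_F$. This is only a first step. Homomorphisms into $\tx{PGL}_n$, $\tx{Spin}_n$ or $E_8$ can be conjugate element by element without being conjugate \cite{Lar}, and the same happens for $L$-groups of tori. Indeed, one can sometimes twist $\eta$ so that $\eta\circ\phi^H$ changes while the conjugacy class of every $\eta\phi^H(w)$ stays the same. Our theorem therefore includes the assertion that the transfer factors are matched with the correct $L$-embedding, which Satake parameters alone cannot detect. Three ideas take us from elements to parameters.
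\begin{itemize}
\item Test functions at two auxiliary places force the global parameters on $H$ to have large monodromy. The ambiguity is then confined to a finite cohomology group.
\item A positivity argument removes the automorphic representations of $G$ that have no partner on $H$, over which we have no such control.
\item When $H$ is a torus, we kill the finite group by globalizing with a Galois group strictly larger than the local one. That case then serves as a local input for the general case.
\end{itemize}

The main result is stated in Section \ref{sec:main}. Section \ref{sec:ell} supplies the harmonic analysis that we need in small characteristic, including the positivity lemma. Section \ref{sec:tf} sets up the comparison of trace formulas and carries out the first step. Section \ref{sec:rig} studies the global parameters, and Section \ref{sec:chid} treats endoscopic tori and completes the proof.

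Several earlier works are closely related. Fintzen, Kaletha and Spice \cite{FKS23} extended \cite{Kal11} to regular supercuspidal packets for large $p$, and Cotner and Feng \cite{CF26} compare the parameters used there with those of Fargues and Scholze. For many classical $p$-adic groups the latter have been matched with the endoscopic classification, see \cite{DHKZ}. Fu \cite{Fu25} constructs, in every non-empty packet with elliptic parameter, a virtual character that is stable on the elliptic set. These are examples of our $\theta^H$. We depend on the fundamental lemma in positive characteristic, due in full generality to Bartling and Ito \cite{BI26}, and on Dillery's transfer factors \cite{Dil20,Dil21}. Extracting local identities from a simple trace formula is the method of Clozel \cite{Clo90} and Hales \cite{Hal95}, which Lemaire and Mishra \cite{LM17} used in positive characteristic. The use of purity to control monodromy follows \cite{GHS24}. The test functions in Lemma \ref{lem:pos} are modelled on the depth projector of \cite{BKV16}.

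\tableofcontents

\section{Notation}

The residue field of $F$ has $q$ elements. The Galois and Weil groups of a local or global field $k$ are $\Gamma_k$ and $W_k$. Reductive groups are connected. For such a group $G$ we write $Z_G$ for the center, $A_G$ for its maximal split torus, $\Omega_G$ for the Weyl group, $D$ for the Weyl discriminant, and $\mf{c}_G=G/\!/G$. The preimage of a maximal torus $T$ in the simply connected cover $G_\tx{sc}$ of $G_\tx{der}$ is $T_\tx{sc}$. The center of the simply connected cover of $\hat G_\tx{der}$ is $\hat Z_\tx{sc}$.

A strongly regular point $a\in\mf{c}_G(k)$ determines a $k$-torus $T_a$. The elements of $G(k)$ above $a$ form a stable class, which may be empty. We write $G(F)_\tx{sr}$ for the strongly regular semi-simple elements, $G(F)_\tx{ell}$ for the elliptic ones among them, and $G(F)^1$ for the common kernel of the unramified characters.

For $f,f'\in C_c^\infty(G(F))$ we write $f\equiv f'$ if they have the same trace in every irreducible representation. We use two standard theorems, valid in any characteristic.
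\begin{itemize}
\item \emph{Density} \cite{HL17}: if $f\equiv f'$, every invariant distribution takes the same value on $f$ and $f'$.
\item \emph{Finiteness} \cite[\S3]{BDK86}: if $f$ has trace zero in all properly parabolically induced representations, then the cuspidal supports of the $\pi$ with $\tr\pi(f)\neq0$ form finitely many orbits under the unramified characters of $G(F)$.
\end{itemize}

An \emph{extended triple} $(H,s,\eta)$ consists of a quasi-split group $H$, a Galois-fixed $s\in Z(\hat H)$, and an $L$-embedding $\eta$ identifying $\hat H$ with the connected centralizer of $s$ in $\hat G$. We assume that $s$ has finite order and that $\eta$ is inflated from a finite Galois group. For an elliptic triple over $F$ this is achieved by a central change of $s$ and an unramified twist. We fix a maximal torus $\hat T\subset\hat H\subset\hat G$ and give it the Galois action $\sigma_H$ coming from $H$. There is a finite map $\mf{c}_H\to\mf{c}_G$. A point $b\in\mf{c}_H(k)$ with strongly regular image is called $G$-regular. For such a point, $s$ gives a Galois-fixed element $\kappa_b\in\hat T_b$.

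For a finite group $\Sigma$ and a $\Sigma$-module $M$, let $\Sha(\Sigma,M)\subset H^1(\Sigma,M)$ consist of the classes that vanish on every cyclic subgroup. This group is unchanged if $\Sigma$ is replaced by a quotient through which it acts. It vanishes if the Sylow subgroups of $\Sigma$ are cyclic. If $M$ is induced from a $\Sigma_1$-module $M_1$, Shapiro's lemma embeds it in $\Sha(\Sigma_1,M_1)$.

\section{Statement of the main result}\label{sec:main}

\subsection{Review of the parametrization of Genestier and Lafforgue}

Fix $\ell\neq p$ and an isomorphism $\overline\Q_\ell\cong\C$. A \emph{parameter} is a $\hat G$-conjugacy class of continuous semi-simple $L$-homomorphisms $W_F\to{^LG}$. It is \emph{elliptic} if it factors through no proper Levi subgroup. Let $\mc{Z}(G)$ be the algebra generated by the functions
\[ \phi\mapsto\beta(\phi(w_1),\dots,\phi(w_n)), \]
where $w_i\in W_F$ and $\beta$ is a regular function on $\prod_i\hat G\rtimes w_i$ invariant under simultaneous conjugation by $\hat G$. This algebra separates parameters. Let $\mc{Z}_1(G)$ be the subalgebra generated by the functions with $n=1$. Two homomorphisms are \emph{element-conjugate} if their values at each element have $\hat G$-conjugate semi-simple parts.

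We use the following properties of the map $\pi\mapsto\phi_\pi$. See Th\'eor\`eme 0.1 of \cite{GL} and its extension there to non-split groups, as well as \cite[Thm.~I.9.6]{FS} and \cite{LH23}.
\begin{enumerate}
\item[(P1)] For $z\in\mc{Z}(G)$ the function $\pi\mapsto z(\phi_\pi)$ belongs to the Bernstein center. We write $z*f$ for its action on test functions.
\item[(P2)] The map is the Langlands correspondence for tori. It is compatible with normalized parabolic induction, with twisting by characters, and with restriction along homomorphisms with normal image. In particular it is invariant under the adjoint group.
\item[(P3)] Let $K$ be a global function field and $\Pi$ a cuspidal automorphic representation over $K$ with central character of finite order. There is a continuous semi-simple $\ell$-adic $L$-homomorphism $\sigma$ on $\Gamma_K$ \cite{Laf18}, unramified almost everywhere, whose restriction to each $W_{K_x}$ has semi-simplification $\phi_{\Pi_x}$.
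\end{enumerate}
Class field theory is normalized as in \cite{LS87}. Passing to contragredients interchanges the two possible conventions. An extended triple gives a homomorphism $\eta^*:\mc{Z}(G)\to\mc{Z}(H)$, and we abbreviate $(\eta^*z)*f^H$ to $z*f^H$.

\begin{lem}\label{lem:fin}
Let $\mf{X}$ be a finite union of components of the Bernstein varieties of $G$ and $H$. Then $\C[\mf{X}]$ is finite over the image of $\mc{Z}_1(G)$, and this image is Noetherian.
\end{lem}
\pf A component is a finite quotient of a torus $\mc{T}=(Z(\hat M)^{\Gamma_F})^\circ$, and the point $\chi\in\mc{T}$ multiplies the image of a Frobenius element by $\chi$. Take a faithful self-dual representation of a finite form of $^LG$. The eigenvalues of Frobenius in it are integral over $\mc{Z}_1(G)$. They are non-zero multiples of characters of $\mc{T}$ which generate $\C[\mc{T}]$. The last claim is the Artin--Tate lemma.\qed

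\subsection{Transfer and the endoscopic lift}

We normalize characters and orbital integrals by
\[ \theta_\pi=|D|^{1/2}\Theta_\pi,\qquad \Phi(\gamma,f)=|D(\gamma)|^{1/2}\int_{T_\gamma(F)\backslash G(F)}f(g^{-1}\gamma g)\,dg, \]
with corresponding measures on isomorphic tori. Let $\Delta$ be the transfer factor of \cite{LS87,Dil20} without the term $\Delta_{IV}$. Its non-zero values may be taken of absolute value one, and
\[ \Delta(b,\gamma')=\Delta(b,\gamma)\langle\tx{inv}(\gamma,\gamma'),\kappa_b\rangle^{-1}. \]
For $G$-regular $b\in\mf{c}_H(F)$ put
\[ f^{[H]}(b)=\sum_\gamma\Delta(b,\gamma)\Phi(\gamma,f),\qquad \Phi^\tx{st}(b,f^H)=\sum_{\gamma^H\mapsto b}\Phi(\gamma^H,f^H), \]
both sums being over conjugacy classes. The functions $f$ and $f^H$ \emph{match} if these agree for all $b$.

A matching pair is \emph{regular} if $f$ is supported on strongly regular elements and $f^H$ on $G$-regular ones. It is \emph{elliptic} if these elements are moreover elliptic. Every $f\in C_c^\infty(G(F)_\tx{sr})$ belongs to a regular pair, since orbital integrals can be prescribed freely on the strongly regular set. Multiplication by a locally constant function on $\mf{c}_G(F)$ preserves matching.

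Now let $H$ be elliptic. Fix a cocompact lattice $\Xi\subset A_G(F)=A_H(F)$ such that $\Delta(\xi b,\xi\gamma)=\Delta(b,\gamma)$ for $\xi\in\Xi$. We consider representations trivial on $\Xi$, which by twisting is no loss. Let $\mc{E}(G)$ be the Hilbert space of $\Xi$-invariant class functions on $G(F)_\tx{ell}$ with inner product
\[ (\theta,\theta')=\sum_T|N(T)(F)/T(F)|^{-1}\int_{T(F)/\Xi}\theta(t)\overline{\theta'(t)}\,dt . \]
Here $T$ runs over the conjugacy classes of elliptic maximal tori, and $dt$ has mass one. We will see that $\theta_\pi\in\mc{E}(G)$. Let $\mc{E}(G)_\phi$ be the closed span of the $\theta_\pi$ with $\pi\in\Pi_G(\phi)$. A superscript st denotes the subspace of stable functions. The lift of a stable function $\theta^H$ is
\[ \Lift\theta^H(\gamma)=\sum_b\Delta(b,\gamma)\theta^H(b). \]
This is a bounded operator $\mc{E}(H)^\tx{st}\to\mc{E}(G)$. Indeed, the number of terms and the number of conjugacy classes in a stable class are both bounded.

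\subsection{Statement of the main result}

\begin{thm}\label{thm:main}
Let $G$ be any reductive group over $F$, let $(H,s,\eta)$ be an elliptic extended triple, $\phi^H$ a parameter for $H$, and $\phi=\eta\circ\phi^H$.
\begin{enumerate}
\item The spaces $\mc{E}(G)$ and $\mc{E}(H)^\tx{st}$ are the Hilbert direct sums of their subspaces attached to the various parameters.
\item The lift maps $\mc{E}(H)^\tx{st}_{\phi^H}$ into $\mc{E}(G)_\phi$.
\item Suppose that $\phi$ is elliptic. Let $\theta^H$ be a finite linear combination of characters from $\Pi_H(\phi^H)$ which is stable on $H(F)_\tx{ell}$. Then $\theta^H$ is stable on $H(F)_\tx{sr}$, and
\[ \Lift\theta^H=\sum_{\pi\in\Pi_G(\phi)}(\Lift\theta^H,\theta_\pi)\,\theta_\pi \]
as distributions on $G(F)_\tx{sr}$. Only finitely many terms are non-zero on a given test function.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:span}
Suppose that $G_\tx{der}$ is simply connected. Then $\mc{E}(G)_\phi$ is the closed span of the lifts of the spaces $\mc{E}(H)^\tx{st}_{\phi^H}$, taken over all elliptic triples and all $\phi^H$ with $\eta\circ\phi^H=\phi$. In particular, if the centralizer of $\phi$ is central in $\hat G$, every member of $\Pi_G(\phi)$ has a character that is stable on the elliptic set.
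\end{cor}

Both will be deduced from the following statement.

\begin{thm}\label{thm:op}
Suppose that $G_\tx{der}$ is simply connected and $(H,s,\eta)$ is elliptic. If $(f,f^H)$ is an elliptic pair, then $z*f$ and $z*f^H$ match for every $z\in\mc{Z}(G)$.
\end{thm}

\section{Elliptic characters}\label{sec:ell}

\subsection{An integrability lemma}

We need the elliptic orthogonality relations, and hence the integrability of characters at compact elements. This is known under hypotheses on $p$, see \cite{Tsa26}. We include a proof without such hypotheses, which combines the submersion principle of \cite{HC81} with the character formula of \cite{MS10}.

For a facet $\sigma$ of the reduced building let $U_\sigma=U_\sigma^{(e)}$ be the group of \cite{SS97}. An irreducible $(\pi,V)$ has \emph{level at most $e$} if $V=\sum_\sigma V^{U_\sigma}$. Otherwise all $V^{U_\sigma}$ vanish. The condition depends only on the Bernstein component \cite[I.3]{SS97}.

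For a finite convex subcomplex $\Sigma$ put $V_\Sigma=\sum_{\sigma\subset\Sigma}V^{U_\sigma}$. If $x$ preserves $\Sigma$, then by \cite[Thm.~2.4, Prop.~4.1]{MS10}
\begin{equation}\label{eq:ms}
\tr(x|V_\Sigma)=\sum_{\sigma\subset\Sigma,\ x\sigma=\sigma}\epsilon_\sigma(x)\,\tr(x|V^{U_\sigma}),
\end{equation}
where $\epsilon_\sigma$ is $(-1)^{\dim\sigma}$ times the orientation character.

\begin{pro}\label{pro:int}
Let $\pi$ have level at most $e$. On the stabilizer of any point $o$ of the building, the distribution character of $\pi$ is given by a locally integrable function. For $\gamma\in G(F)_\tx{ell}$ we have the finite sum
\begin{equation}\label{eq:ellchar}
\Theta_\pi(\gamma)=\sum_{\gamma\sigma=\sigma}\epsilon_\sigma(\gamma)\,\tr(\gamma|V^{U_\sigma}).
\end{equation}
\end{pro}
\pf Let $K_n$, $n\geq1$, be the congruence subgroups of the parahoric group scheme at $o$. Let $K=K_1$ and let $X$ be a coset of $K$ in the stabilizer of $o$. Below, $C$ and $\epsilon$ are positive constants independent of $n$, $N$ and $x\in X$. For regular $x$ put $d(x)=\max(1,\tx{val}\,D(x))$.

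The fixed complex $\Sigma_N$ of $K_N$ is convex and is preserved by $X$. For large $N$ it lies between the balls about $o$ of radii $N/C$ and $CN$. Put $V_N=V_{\Sigma_N}$.

For each standard maximal parabolic $M_iU_i$ choose $b_i\in A_{M_i}(F)$ strictly contracting $U_i$. By the Cartan decomposition, every element of $G(F)$ is, modulo the center, of the form $kcag$. Here $k\in K$, $c$ lies in a finite set, $g$ lies in a compact set, and $a=\prod b_i^{m_i}$ with $m_i\geq0$. This has two consequences.
\begin{itemize}
\item The number of $K$-orbits of facets in $\Sigma_N$ is at most $CN^C$.
\item There are finitely many compact groups $J\subset K$, each open in $P(F)$ for a minimal parabolic $P$, such that every $U_\sigma$ contains a $K$-conjugate of one of them.
\end{itemize}

\underline{Claim 1:} $V^{K_n}\subset V_{Cn}$.

The space $V$ is spanned by the $\pi(kca)V_0$ for a finite-dimensional $V_0$. Jacquet modules have finite length. So there are monic polynomials $Q_i$ such that $Q_i(\pi(b_i))V_0$ is killed by averaging over a compact open subgroup of $U_i(F)$. If $m_i\geq Cn$, conjugation by $ca$ moves this subgroup into $K_n$. Then averaging over $K_n$ kills $\pi(ca)Q_i(\pi(b_i))V_0$. By induction, $V^{K_n}$ is spanned by $K_n$-averages of vectors in $\pi(kca)V_0$ with all $m_i\leq Cn+\deg Q_i$. These lie in $V_{Cn}$, after enlarging $C$.

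\underline{Claim 2:} For regular $x\in X$, the operator $T_x=\int_K\pi(kxk^{-1})dk$ has image in $V^{K_n}$ whenever $n\geq Cd(x)$.

Since $T_x$ commutes with $K$, it suffices to apply it to a vector fixed by one of the groups $J$. On such a vector it acts as the image of Haar measure under $K\times J\to G(F)$, $(k,j)\mapsto kxk^{-1}j$.

For regular semi-simple $y$, over an algebraic closure, we have $(1-\tx{Ad}\,y^{-1})\mf{g}+\mf{p}=\mf{g}$. Indeed, a linear form killing the first summand is fixed by a maximal torus, so its orbit is closed. If it also kills $\mf{p}$, its orbit has $0$ in its closure.

By the Nullstellensatz, a power of $D$ lies in the ideal of maximal minors of the differential of our map. So the differential has a right inverse of norm at most $\delta^{-1}$, with $\delta=q^{-Cd(x)}$. By Hensel's lemma, in coordinates, each ball of radius $\delta/C$ is mapped onto a coset of a lattice containing the ball of radius $\delta^2/C$, and Haar measure goes to Haar measure. The image measure is thus left invariant under $K_n$ for $n\geq Cd(x)$, after enlarging $C$.

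\underline{Claim 3:} For each $J$ there is a probability measure $\nu$ on $J$ such that $\nu\{j:\tx{val}\,D(xj)\geq m\}\leq Cq^{-\epsilon m}$ for all $x\in X$ and $m\geq 0$.

The function $D$ does not vanish identically on $xP$. Otherwise it would vanish on $PxP$, whose closure contains a Borel subgroup. As $P$ is unirational, there is a dominant rational map $\rho$ from an affine space to $P$ with $\rho(0)=1$. Let $\nu$ be the image of Haar measure on a small ball about $0$. Up to a fixed denominator, the functions $D(x\rho(\cdot))$ form a compact family of non-zero polynomials of bounded degree. The claim is now the standard estimate for sublevel sets of polynomials \cite[\S2]{KT07}.

Put $\Theta_N(x)=\tr(x|V_N)$. These functions converge to the character as distributions on $X$. By Claims 1 and 2, $T_x$ kills $V_{N+1}/V_N$ when $N\geq Cd(x)$, and then $\Theta_{N+1}(x)=\Theta_N(x)$. With \eqref{eq:ms} we obtain, for large $N$,
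\[ \|\Theta_{N+1}-\Theta_N\|_{L^1(X)}\leq C\sum_{\sigma\subset\Sigma_{N+1}}\tx{vol}\{x\in X: x\sigma=\sigma,\ d(x)\geq N/C\}. \]
The elements of $X$ fixing $\sigma$, if there are any, form a coset of the stabilizer $K_\sigma$ of $\sigma$ in $K$. This stabilizer contains a $K$-conjugate of some $J$. By Claim 3 the summand is at most $Cq^{-\epsilon N}\tx{vol}(K_\sigma)$. The volumes $\tx{vol}(K_\sigma)$ add up to $\tx{vol}(K)$ over each $K$-orbit. So the right side is at most $CN^Cq^{-\epsilon N}$, and $\Theta_N$ converges in $L^1(X)$.

A regular elliptic element fixes only finitely many facets, so \eqref{eq:ms} also gives \eqref{eq:ellchar}.\qed

\subsection{Orthogonality}\label{sec:orth}

Put $\bar G=G(F)/\Xi$. Summing over $\Xi$ sends test functions on $G(F)$ to test functions on $\bar G$. It preserves matching and commutes with $\mc{Z}(G)$. A section is given by restricting to a finite union of cosets of $G(F)^1$ that represent $G(F)/G(F)^1\Xi$. This section also preserves matching. The traces of the restricted function are linear combinations of the traces of the original one in unramified twists. In this way the density and finiteness theorems pass to $\bar G$.

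For an irreducible representation $\pi$ of $\bar G$, define the Euler--Poincar\'e function
\[ f_\pi=\sum_\sigma\tx{vol}(\bar G_\sigma)^{-1}\,\epsilon_\sigma\,\overline{\tr(\,\cdot\,|V^{U_\sigma})}\,1_{\bar G_\sigma}, \]
where $\sigma$ runs over the orbits of facets. By \cite[III.4]{SS97}, $\tr\pi'(f_\pi)$ is the Euler characteristic of $\tx{Ext}^*_{\bar G}(\pi,\pi')$. It vanishes if the cuspidal supports differ.

In a family of properly induced representations this trace is a regular function which vanishes generically, so it is zero. By parabolic descent and the density theorem, the non-elliptic orbital integrals of $f_\pi$ vanish. By \eqref{eq:ellchar}, the elliptic ones equal $\overline{\theta_\pi}$. Proposition \ref{pro:int} and the Weyl integration formula now give
\[ \tr\pi'(f_\pi)=(\theta_{\pi'},\theta_\pi). \]
Thus $\theta_\pi\in\mc{E}(G)$, characters with different parameters are orthogonal, and supercuspidal characters are orthonormal. Let $e_\phi$ be the orthogonal projection onto $\mc{E}(G)_\phi$.

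Call $f\in C_c^\infty(\bar G)$ an \emph{elliptic function} if $f\equiv\sum\bar c_if_{\pi_i}$ for a finite sum. In that case put $\theta(f)=\sum c_i\theta_{\pi_i}$. The orbital integrals of $f$ are $\overline{\theta(f)}$ on the elliptic set and zero elsewhere. Moreover $\tr\pi(f)=(\theta_\pi,\theta(f))$. For $z\in\mc{Z}(G)$, the function $z*f$ is again elliptic, with
\begin{equation}\label{eq:zact}
\theta(z*f)=\sum_\phi\overline{z(\phi)}\,e_\phi\theta(f).
\end{equation}
A function whose traces are supported on finitely many supercuspidal representations is elliptic.

\begin{lem}\label{lem:dense}
Every $f\in C_c^\infty(\bar G)$ supported on $G(F)_\tx{ell}$ is elliptic. Consequently $\mc{E}(G)$ is the Hilbert direct sum of the $\mc{E}(G)_\phi$.
\end{lem}
\pf We have $\tr\pi(f)=(\theta_\pi,\overline{\Phi(\cdot,f)})$. By the finiteness theorem this vanishes outside finitely many cuspidal supports. So the projection of $\overline{\Phi(\cdot,f)}$ to the closed span of all characters is a finite sum $\sum c_i\theta_{\pi_i}$, and $f\equiv\sum\bar c_if_{\pi_i}$. The functions $\overline{\Phi(\cdot,f)}$ are dense in $\mc{E}(G)$, which gives the second claim.\qed

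If $f$ and $f^H$ are matching elliptic functions and $\theta^H\in\mc{E}(H)^\tx{st}$, the definitions give
\begin{equation}\label{eq:adj}
(\Lift\theta^H,\theta(f))=(\theta^H,\theta(f^H)).
\end{equation}

\subsection{A positivity lemma}

\begin{lem}\label{lem:pos}
Let $e$ be the sum of the projections $e_\phi$ over some set of parameters. Let $\mu$ be a finite linear combination of evaluations at points of $G(F)_\tx{ell}$. If $\mu(e\theta(g))=0$ for all $g$ supported on $G(F)_\tx{ell}$, then $\mu(e\theta(g))=0$ for all elliptic functions $g$.
\end{lem}
\pf For $\gamma\in G(F)_\tx{ell}$, let $g_{\gamma,n}$ be the sum, over the facets $\sigma$ fixed by $\gamma$, of $|D(\gamma)|^{1/2}\epsilon_\sigma(\gamma)$ times the probability measure on $\gamma U_\sigma^{(n)}$. By \eqref{eq:ellchar}, its trace in $\pi$ is $\theta_\pi(\gamma)$ if $\pi$ has level at most $n$, and zero otherwise. The finite set of facets does not depend on $n$. So $g_{\gamma,n}$ is supported on $G(F)_\tx{ell}$ when $n$ is large.

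Form the linear combination $g_n$ of these functions that corresponds to $\mu$, and put $\theta_n=\theta(g_n)$. Then $\theta_n$ is a combination of characters of level at most $n$, and $\mu(\theta)=(\theta,\theta_n)$ for every such combination $\theta$. For large $n$ the hypothesis gives
\[ 0=\mu(e\theta_n)=(e\theta_n,\theta_n)=\|e\theta_n\|^2. \]
Hence $\mu(e\theta)=(\theta,e\theta_n)=0$ for every finite combination $\theta$ of characters, on taking $n$ large.\qed

\subsection{Contracting elements}\label{sec:contr}

Let $P=MU$ be a parabolic subgroup. Let $M^+$ be the open and closed set of elements of $M(F)$ that are compact modulo $A_M(F)$ and strictly contract $U$. Conjugation gives an open embedding $G(F)\times^{M(F)}M^+\to G(F)$ \cite{Del76}. Integration along the fibers attaches to each $\psi\in C_c^\infty(M^+)$ a function $f_\psi\in C_c^\infty(G(F))$. Its orbital integrals equal those of $\psi$ on $M^+$ and vanish off the conjugates of $M^+$. Casselman's theorem \cite[\S5]{Cas77} says that
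\begin{equation}\label{eq:cas}
\tr\pi(f_\psi)=\tr(r_P\pi)(\psi),
\end{equation}
where $r_P$ is the normalized Jacquet functor. Its proof compares the trace of $K'mK'$ on $\pi$ with that of $m(K'\cap M)$ on $r_P\pi$, for small compact open $K'$, and does not need $m$ to be regular. By (P2), for $z\in\mc{Z}(G)$ and $\psi'\in C_c^\infty(M^+)$ we get
\begin{equation}\label{eq:casz}
\psi'\equiv z*\psi\quad\Longrightarrow\quad f_{\psi'}\equiv z*f_\psi .
\end{equation}

\section{A comparison of trace formulas}\label{sec:tf}

\subsection{Global data}

A \emph{global datum} consists of
\begin{itemize}
\item a global function field $K$, with adeles $\A$ and $\Gamma=\Gamma_K$;
\item a reductive $K$-group $G$ with simply connected derived group;
\item an extended triple $(H,s,\eta)$ over $K$, inflated from a finite Galois extension $E/K$;
\item three distinct places $v,u,u_1$.
\end{itemize}
Put $\mf{A}=\Sha(\tx{Gal}(E/K),\hat T)$, and write $\Gamma_x$ for a decomposition group at $x$. We require the following.
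\begin{enumerate}
\item[(G1)] $H$ is elliptic at $v$ and $u$, and $G$ is quasi-split at all other places.
\item[(G2)] $\Gamma_u$ and $\Gamma$ have the same fixed points in $\hat Z_\tx{sc}$.
\item[(G3)] $\mf{A}$ injects into $H^1(\Gamma_{u_1},\hat T)$.
\end{enumerate}
The place of interest is $v$. The following lemma will be used to construct global data.

\begin{lem}\label{lem:glob}
Let $\rho:\Gamma_F\to\Sigma$ be a continuous homomorphism to a finite group, and let $k\geq1$. There is a Galois extension of a global function field $K$ with group $\Sigma$, together with $k$ places of $K$ with completion $F$ at which the decomposition homomorphism is $\rho$.
\end{lem}
\pf Take a global field $K_0$ having $k$ places with completion $F$, and embed $\Sigma$ in a symmetric group $S_n$. By Krasner's lemma there is a polynomial over $K_0$ of degree $n$ which defines at these places the \'etale algebra given by $\rho$. Imposing all cycle types at further places makes its Galois group $S_n$. Let $K$ be the fixed field of $\Sigma$ in its splitting field.\qed

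\begin{lem}\label{lem:wa}
If $S$ is a finite set of places not containing $u_1$, then $H(K)$ is dense in $\prod_{x\in S}H(K_x)$.
\end{lem}
\pf By the Bruhat decomposition it is enough to treat the maximally split maximal torus $T_H$, whose dual is $\hat T$. A character of $\prod_ST_H(K_x)$ trivial on $T_H(K)$ is an automorphic character trivial outside $S$. It comes from a class in $H^1(W_K,\hat T)$ that is locally trivial outside $S$. By Chebotarev's theorem this class lies in $\mf{A}$, and by (G3) it is trivial.\qed

\begin{fct}\label{fct:pts}
Let $L$ be reductive over a local or global function field $k$, and let $a\in\mf{c}_L(k)$ be strongly regular. There is an element of $L(k)$ above $a$ in each of these cases:
\begin{enumerate}
\item $L$ is quasi-split;
\item $k$ is local and $T_a$ is elliptic;
\item $k$ is global, $T_a$ is elliptic at one place, and there is such an element over every completion.
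\end{enumerate}
\end{fct}
\pf The first case is Steinberg's theorem, see \cite[8.6]{BS68}. The fiber over $a$ is a homogeneous space under $L_\tx{sc}$ with stabilizer $T_{a,\tx{sc}}$. Since $H^1(k,L_\tx{sc})=1$ (for global $k$ see \cite{Har75}), the only obstruction is a class in $H^2(k,T_{a,\tx{sc}})$. By Tate--Nakayama duality, this group vanishes in the second case and satisfies the Hasse principle in the third.\qed

Choose a $G$-regular element of $H(K)$ that is elliptic at $u$ and $v$. By Fact \ref{fct:pts} it has an image in $G(K)$. Normalize every local factor $\Delta_x$ to be $1$ on this pair. We use the following two results.
\begin{itemize}
\item \emph{Product formula} (\cite[\S6.4]{LS87}, \cite[\S5.1]{Dil21}). If $\gamma\in G(K)$ is an image of $b\in\mf{c}_H(K)$, then almost all $\Delta_x(b,\gamma)$ equal $1$, and their product is $1$.
\item \emph{Fundamental lemma} (\cite[Thm.~7.4]{BI26}, deduced there from the case of characteristic zero, for which see \cite{Hal95}). At an unramified place, for a suitable normalization of $\Delta_x$, each spherical function $h$ on $G$ matches its image $\eta^*h$ under the map of spherical Hecke algebras defined by $\eta$.
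\end{itemize}
At almost all places our base pair is integral with strongly regular reduction. Evaluating the fundamental lemma for the unit at this pair shows that the two normalizations agree there.

\subsection{The test functions at $u$}

A function is a \emph{supercusp form} if its integral over every two-sided translate of the unipotent radical of a proper parabolic subgroup vanishes.

\begin{lem}\label{lem:u}
Every $G$-regular elliptic point of $\mf{c}_H(K_u)$ has arbitrarily small compact open neighborhoods $\mc{U}$, injecting into $\mf{c}_G(K_u)$, for which there exist supercusp forms $f_u$ and $f_u^H$ with these properties.
\begin{enumerate}
\item $f_u^H$ is supported above $\mc{U}$, and its orbital integrals are constant on stable classes.
\item $f_u$ is supported above the image of $\mc{U}$. For $b\in\mc{U}$, the product $\Delta_u(b,\gamma)\Phi(\gamma,f_u)$ is the same for all images $\gamma$ of $b$.
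\item $f_u^{[H]}(b)=\Phi^\tx{st}(b,f_u^H)\neq0$ for $b\in\mc{U}$.
\end{enumerate}
\end{lem}
\pf Functions $A$ and $A^H$ with these three properties clearly exist. We make them supercusp forms by multiplying both by the same oscillating factor.

Let $T$ be the torus of the given point. The coroots $H_\alpha\in\mf{t}$ are non-zero because $G_\tx{der}$ is simply connected, and $T\to\mf{c}_G$ is \'etale at the point. So there is $\beta\in K_u[\mf{c}_G]$ whose differential along $T$ is non-zero on all $H_\alpha$. We take $\mc{U}$ so small that this remains true on $\mc{U}$.

Let $y$ lie in the support of $A$, with centralizer $T'$, and let $X\in\mf{g}^*$ be the differential of $\beta$ at $y$. It is fixed by $T'$. We claim that $X$ does not vanish on the nilradical $\mf{n}$ of any proper $K_u$-parabolic $P$. Consider the variety of conjugates of $P$ on whose nilradical $X$ vanishes. Its tangent space at a point $P$ is $\mf{n}^\perp/\mf{p}$, for the alternating form $X([\cdot,\cdot])$. The radical of this form is $\mf{t}'$, which meets $\mf{n}$ trivially. So $\dim\mf{n}^\perp=\dim\mf{p}$ and the variety is finite. Its points are therefore fixed by $T'$, that is, they contain $T'$. As $T'$ is elliptic, the claim follows.

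Let $N$ be the unipotent radical of a standard proper parabolic, and let $K_0$ be a compact open subgroup acting transitively on the corresponding flag variety. By the claim, the map
\[ (g,k,n)\mapsto(g,k,\beta(gknk^{-1})),\qquad k\in K_0,\ n\in N(K_u), \]
is submersive on the compact open set where $g$ and $gknk^{-1}$ lie in the support of $A$. So the image of the measure $A(gknk^{-1})\,dg\,dk\,dn$ is smooth and compactly supported. Its Fourier transform in the last variable vanishes at all sufficiently large arguments $\lambda$, uniformly in $(g,k)$. Thus, for a non-trivial additive character $\chi$ and large $\lambda$, the function $f_u=A\cdot\chi(\lambda\beta)$ is a supercusp form. The same argument applies to $f_u^H=A^H\cdot\chi(\lambda\beta)$.\qed

\subsection{The geometric sides}

Choose a cocompact lattice $\Xi\subset A_G(K_{u_1})$ under which $\Delta_{u_1}$ is invariant. Here $A_G=A_H$ is the maximal $K$-split central torus. Let $L$ be $G$ or $H$. Each of the finitely many classes $\alpha\in\ker^1(K,L)$ gives an inner form $L_\alpha$ with the same adelic group. Let $I^L(f)$ be the trace of $f$ on the sum over $\alpha$ of the spaces of cusp forms on $L_\alpha(K)\Xi\backslash L(\A)$. These spaces are finite-dimensional at each level.

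To separate $H$ from the other endoscopic groups we average over automorphisms. Embed $Z_G$ in an induced torus $\tilde Z$, and put
\[ \tilde G=(G\times\tilde Z)/Z_G,\qquad \tilde D=\tilde G/G_\tx{der}. \]
The dual of $\tilde G$ has simply connected derived group and center $\hat{\tilde D}$. The map $\tilde G(\A)\to\tilde D(\A)$ is onto.

Let $\gamma\in G(K)$ be strongly regular with centralizer $T$, let $\kappa$ be a Galois-fixed element of the dual of $T$, and let $\Phi^\kappa$ be the adelic $\kappa$-orbital integral. For $x\in\tilde G(\A)$, the invariant of $\gamma$ and its conjugate by $x$ is given by the connecting map of $1\to T\to\tilde T\to\tilde G/G\to1$. Tate--Nakayama duality is compatible with connecting maps, so
\[ \Phi^\kappa(\gamma,f^x)=\omega_\kappa(x)\Phi^\kappa(\gamma,f). \]
Here $f^x$ is the conjugate of $f$. Up to a universal sign, $\omega_\kappa$ is the character of $\tilde D(\A)/\tilde D(K)$ attached to the cocycle $\sigma\mapsto\sigma(\tilde\kappa)\tilde\kappa^{-1}$, where $\tilde\kappa$ lifts $\kappa$ to the dual of $\tilde T$. It is trivial on $\tilde Z(\A)$. Fix a lift $\tilde s$ of $s$ and define $\omega_H$ in the same way from $\sigma_H(\tilde s)\tilde s^{-1}$.

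Fix a compact open subgroup $\tilde{\mc{K}}\subset\tilde G(\A)$. The quotient of $\tilde D(\A)$ by $\tilde D(K)$ and the images of $\tilde Z(\A)$ and $\tilde{\mc{K}}$ is finite. Let $\mc{C}$ be a finite union of cosets of $\tilde{\mc{K}}$ representing it, and put
\[ f^\omega=\int_{\mc{C}}\omega_H(x)^{-1}f^x\,dx. \]
Then $\Phi^\kappa(\gamma,f^\omega)$ equals $\tx{vol}(\mc{C})\Phi^\kappa(\gamma,f)$ if $\omega_\kappa=\omega_H$, and vanishes otherwise. Note that $\mc{C}$ does not depend on $f$.

\begin{pro}\label{pro:geom}
For a suitable measure on $\mc{C}$ there are numbers $m(b)>0$ with the following property. For any factorizable $f$ and $f^H$ whose components at $u$ are as in Lemma \ref{lem:u},
\[ I^G(f^\omega)=\sum_{b,\xi}m(b)\prod_xf_x^{[H]}(b\xi),\qquad I^H(f^H)=\sum_{b,\xi}m(b)\prod_x\Phi^\tx{st}(b\xi,f^H_x). \]
The sums run over $b\in\mf{c}_H(K)\cap\mc{U}$ and $\xi\in\Xi$, and have finitely many non-zero terms.
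\end{pro}
\pf We follow the stabilization in \cite[\S9]{Kot86}. Because the component at $u$ is a supercusp form, the trace is the integral of the kernel over the diagonal. Only strongly regular classes $a\in\mf{c}_L(K)$ that are elliptic at $u$ contribute, and only finitely many of them. By Fact \ref{fct:pts} such a class has a representative $\gamma\in L(K)$. Let $T=T_a$.

The conjugacy classes above $a$ in $L(K_x)$ correspond to the image $\mf{D}_x$ of $H^1(K_x,T_\tx{sc})$ in $H^1(K_x,T)$. The classes in the various $L_\alpha(K)$ correspond to the elements of $H^1(K,T)$ lying in every $\mf{D}_x$. By Tate--Nakayama duality, an element of $\bigoplus\mf{D}_x$ comes from $H^1(K,T)$ exactly when it is orthogonal to the finite group $\mf{K}_L=\hat T_a^\Gamma/Z(\hat L)^\Gamma$. It then has $|\ker^1(K,T)|$ preimages. Fourier inversion gives
\begin{equation}\label{eq:prestab}
I^L(f)=\sum_{a,\xi}\frac{\tx{vol}(T(K)\Xi\backslash T(\A))\,|\ker^1(K,T)|}{|\mf{K}_L|}\sum_{\kappa\in\mf{K}_L}\Phi^\kappa(\gamma\xi,f).
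\end{equation}

As $T$ is elliptic at $u$, a Galois-fixed $\kappa$ is trivial on $\mf{D}_u$ only if it lies in $Z(\hat L)$. For $L=H$, property 1 of Lemma \ref{lem:u} therefore leaves only $\kappa=1$. This gives the second formula, with $m(b)$ the coefficient in \eqref{eq:prestab}.

Now let $L=G$, and suppose $(a,\kappa)$ contributes to $I^G(f^\omega)$. By property 2, there is a unique $b\in\mc{U}$ above $a$, and $\kappa\in\kappa_bZ(\hat G)$. We claim that $b$ is $K$-rational.

A point of the maximal torus of $H$ above $b$ identifies $\hat T_a$ with $\hat T$. It carries the Galois action to $w_\sigma\sigma_H$, where $w_\sigma\in\Omega_G$, and $w_\sigma\in\Omega_H$ for $\sigma\in\Gamma_u$. Since $\kappa$ is Galois-fixed, $w_\sigma$ fixes $s$ modulo $Z(\hat G)$. So $\zeta_\sigma=w_\sigma(\tilde s)\tilde s^{-1}$ is a cocycle in $\hat Z_\tx{sc}$, trivial on $\Gamma_u$. The character of $\tilde D(\A)$ attached to it is $\omega_\kappa\omega_H^{-1}$, which is trivial. Hence $\zeta$ is everywhere locally trivial in $\hat{\tilde D}$. It is then locally trivial in $\hat Z_\tx{sc}$, because the quotient $\hat{\tilde D}/\hat Z_\tx{sc}$ is dual to the induced torus $\tilde Z$.

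The module $\hat Z_\tx{sc}$ is a sum of modules induced from the simple factors. On each of these the Galois group acts through a subgroup of $S_3$. So $\Sha$ vanishes for $\hat Z_\tx{sc}$, and $\zeta$ is the coboundary of some $y\in\hat Z_\tx{sc}$. This $y$ is fixed by $\Gamma_u$, hence by $\Gamma$ according to (G2). Thus $w_\sigma$ fixes $\tilde s$ for all $\sigma$. The centralizer of $\tilde s$ is connected, so $w_\sigma\in\Omega_H$, which proves the claim. It follows that $\kappa=\kappa_b$ in $\mf{K}_G$.

Conversely, each $b\in\mf{c}_H(K)\cap\mc{U}$ has $\omega_{\kappa_b}=\omega_H$. If $b$ has an image $\gamma\in G(K)$, the product formula gives $\Phi^{\kappa_b}(\gamma\xi,f)=\prod_xf_x^{[H]}(b\xi)$. If it has none, then by Fact \ref{fct:pts} it has none at some place, and the product is zero. Finally $|\mf{K}_G|/|\mf{K}_H|=[Z(\hat H)^\Gamma:Z(\hat G)^\Gamma]$ does not depend on $b$. We absorb this constant in the measure on $\mc{C}$.\qed

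\subsection{Operators in one variable}\label{sec:one}

Fix a place $x\neq u,u_1$. A \emph{test datum} for $x$ consists of
\begin{itemize}
\item a finite set $S\supset\{x,v,u,u_1\}$ of places, outside which everything is unramified, the fundamental lemma holds, and $\mc{C}$ is integral;
\item a choice of $\mc{U},f_u,f_u^H$ as in Lemma \ref{lem:u};
\item a matching pair $(f_y,f_y^H)$ for each $y\in S\smallsetminus\{x,u\}$.
\end{itemize}
Let $\mathbb{T}$ be the spherical Hecke algebra of $G$ outside $S$. For $h\in\mathbb{T}$ and test functions $g,g^H$ at $x$, put
\[ J(g,h)=I^G\big((g\otimes f_{S\smallsetminus x}\otimes h)^\omega\big),\qquad J^H(g^H,h)=I^H(g^H\otimes f^H_{S\smallsetminus x}\otimes\eta^*h). \]

\begin{lem}\label{lem:comp}
If $g$ and $g^H$ match, then $J(g,h)=J^H(g^H,h)$ for all $h$.

Conversely, fix matching pairs at finitely many places outside $\{x,v,u,u_1\}$, each having a non-zero stable orbital integral at some $G$-regular point. If $J(g,1)=J^H(g^H,1)$ for all test data containing these pairs, then $g$ and $g^H$ match.
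\end{lem}
\pf The first claim follows from Proposition \ref{pro:geom} and the fundamental lemma.

For the second, put $\delta=g^{[H]}-\Phi^\tx{st}(\cdot,g^H)$. This function is locally constant on the $G$-regular set. By Lemma \ref{lem:wa} it suffices to show $\delta(b_0)=0$ for $G$-regular $b_0\in H(K)$ with the following properties: $b_0$ is elliptic at $u$, it is elliptic at $v$ if $v\neq x$, and the fixed pairs have non-zero stable orbital integrals at $b_0$.

Choose $S$ so that $b_0$ is integral outside $S$. At the remaining places of $S\smallsetminus\{x,u\}$ the element $b_0$ has an image. There we choose regular pairs with non-zero stable orbital integral at $b_0$. At $u_1$ we take the support inside one coset of $H(K_{u_1})^1$. Proposition \ref{pro:geom} gives
\[ \sum_{b,\xi}m(b)\,\delta(b)\prod_{y\neq x}\Phi^\tx{st}(b\xi,f_y^H)=0. \]
The supports confine $b$ to a finite set, which only shrinks with $\mc{U}$. For a small enough neighborhood $\mc{U}$ of $b_0$, the only term is $b=b_0$, $\xi=1$.\qed

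A cuspidal representation of some $G_\alpha$ or $H_\alpha$, unramified outside $S$, defines a character $c$ of $\mathbb{T}$. We call $c$ its \emph{class}. Grouping the spectral sides by classes gives finite sums
\[ J(g,h)=\sum_cc(h)J_c(g),\qquad J^H(g^H,h)=\sum_cc(h)J^H_c(g^H). \]
By linear independence of characters,
\begin{equation}\label{eq:split}
J_c(g)=J^H_c(g^H)\quad\text{for every $c$, whenever $g$ and $g^H$ match.}
\end{equation}
Attach to each representation its global parameter from (P3), composed with $\eta$ in the case of $H$. By Chebotarev's theorem, the homomorphisms obtained from a given class are element-conjugate.

\begin{pro}\label{pro:one}
At any place $x\neq u,u_1$ of a global datum, if $g$ and $g^H$ match, then so do $z*g$ and $z*g^H$ for all $z\in\mc{Z}_1(G_x)$.
\end{pro}
\pf By (P3), $z$ acts by one scalar $z(c)$ on the components at $x$ of all representations of class $c$. By (P2) it acts by the same scalar on their conjugates under $\mc{C}$. So \eqref{eq:split} gives
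\[ J(z*g,1)=\sum_cz(c)J_c(g)=\sum_cz(c)J^H_c(g^H)=J^H(z*g^H,1) \]
for every test datum. Now apply Lemma \ref{lem:comp}.\qed

\section{Rigidity of global parameters}\label{sec:rig}

We keep a global datum, and use the finite forms $\hat G\rtimes\tx{Gal}(E/K)$ and $\hat H\rtimes\tx{Gal}(E/K)$ of the $L$-groups.

\subsection{Forcing large monodromy}

Let $\mc{W}$ be the finite group of automorphisms of $\hat T$ generated by $\Omega_G$ and the Galois action. Choose a finite $\mc{W}$-stable set $\Lambda\subset X^*(\hat T)$ containing the roots, a regular weight, and generators of $X^*(\hat T)^w$ for each $w\in\mc{W}$. For $\lambda\in\Lambda$ let $V_\lambda$ be the irreducible representation of $\hat G$ with extreme weight $\lambda$.

Call $t\in\hat T$ \emph{generic} if it takes distinct values on distinct weights of $\hat{\mf{g}}\oplus\bigoplus_\Lambda V_\lambda$. A generic element has centralizer $\hat T$, and its Weyl conjugates are generic.

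\begin{lem}\label{lem:big}
There are places $w,w'$ outside any given finite set, and matching pairs at $w$ and $w'$, each with a non-zero stable orbital integral, with the following property. Let $\Pi$ be a cuspidal representation of some $H_\alpha$, trivial on $\Xi$, with $\tr\Pi_w(f^H_w)\neq0$ and $\tr\Pi_{w'}(f^H_{w'})\neq0$. Then the Zariski closure $\mc{G}$ of the image of its parameter $\sigma_\Pi$ contains $\hat H_\tx{der}$ and a generic element of $\hat T$.
\end{lem}
\pf Take $w$ and $w'$ unramified, split in $E$, and with large residue fields.

\emph{The pair at $w'$.} Let $T_0$ be a split maximal torus and $O$ the ring of integers. Choose a tame character $\chi$ of $T_0(O)$ whose parameter sends a generator of tame inertia to a generic element. Let $a\in T_0(K_{w'})$ be strictly contracting for a Borel subgroup of $G$. Let $\psi(at)=\chi(t)^{-1}$ for $t\in T_0(O)$, extended by zero, and put $f_{w'}=f_\psi$ as in Section \ref{sec:contr}.

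The transfer factor is constant on $T_0$. So $f_{w'}$ matches a non-trivial combination $f^H_{w'}$ of the analogous functions on $H$ built from $\Omega_G$-conjugates of $\psi$. By \eqref{eq:cas}, $\Pi_{w'}$ is a constituent of a principal series induced from a character $\chi'$ which extends an $\Omega_G$-conjugate of $\chi$. So, after conjugation in $\hat H$, the group $\mc{G}$ contains a generic $t$.

Since $\Pi_{w'}$ is unitary, $\bar\chi'^{-1}$ is Weyl conjugate to $\chi'$. These two characters agree on $T_0(O)$, where they have trivial stabilizer. So $\chi'$ is unitary. Let $r$ be a representation of $^LH$. Each irreducible constituent of $r\circ\sigma_\Pi$ is pure \cite{Laf02}. Its determinant at $w'$ shows that its weight is zero.

\emph{The pair at $w$.} Choose an unramified elliptic maximal torus of $H_w$ and an integral point in it with $G$-regular reduction. Multiply the units of the two Hecke algebras by the characteristic function of the residue class of this point in $\mf{c}_G$. We get a matching pair $(g,g^H)$ in which $g^H$ is non-negative, non-zero and supported on $H(K_w)_\tx{ell}$. The Steinberg character is a constant sign on the elliptic set, so $\tr\tx{St}(g^H)\neq0$.

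Consider the $\tau$ with $\tr\tau(g^H)\neq0$. By the finiteness theorem, the classes of their Frobenius elements fill out finitely many irreducible closed subsets of $\hat G/\!/\hat G$, all of dimension $\dim Z(\hat H)$. One of them, say $Y$, comes from the unramified twists of $\tx{St}$. Choose a regular function vanishing on the others but not on $Y$, and let $z\in\mc{Z}_1(G_w)$ be its value on Frobenius. By Proposition \ref{pro:one}, $f_w=z*g$ and $f_w^H=z*g^H$ match.

Some twist of $\tx{St}$ has non-zero trace on $f_w^H$. Its character is an alternating sum of characters induced from one-dimensional representations, so it is a stable distribution. Hence $f_w^H$ has a non-zero stable orbital integral.

\emph{The monodromy.} The Frobenius class of $\Pi_w$ lies in $Y$. Up to sign and $\Omega_G$-conjugacy, its logarithmic absolute value is $\rho+\nu$. Here $\rho$ is the half-sum of the positive coroots of $\hat H$, and $\nu$ is central in $\hat{\mf{h}}$. Let $N\in\tx{Lie}\,\mc{G}$ be the monodromy operator of $\sigma_\Pi$ at $w$, and let $h_N$ be the dominant neutral element of a corresponding $\mf{sl}_2$-triple in $\hat{\mf{h}}$.

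The local system $\hat{\mf{g}}\circ\eta\circ\sigma_\Pi$ is pure of weight zero. By \cite[1.8.4]{Del80}, the weights of Frobenius on it at $w$ are the eigenvalues of $h_N$. For the Killing form of $\hat{\mf{g}}$ this gives
\[ \|h_N/2\|^2=\|\rho\|^2+\|\nu\|^2. \]
But $h_N/2$ and $\rho-h_N/2$ are both dominant, so $\|h_N/2\|\leq\|\rho\|$, with equality only if $h_N=2\rho$. Thus $N$ is regular nilpotent in $\hat{\mf{h}}$.

The Lie algebra of $\mc{G}$ is stable under $t$, hence under $\hat T$. So $\mc{G}^\circ\hat T$ is a connected reductive subgroup of $\hat H$ of maximal rank containing a regular unipotent element. A proper subgroup of this kind would centralize a non-central semi-simple element, which a regular unipotent element does not. So $\mc{G}^\circ\hat T=\hat H$, and $\mc{G}$ contains all root subgroups of $\hat H$.\qed

\subsection{Element-conjugate parameters}

\begin{lem}\label{lem:rig}
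Let $\sigma_\Pi$ be as in Lemma \ref{lem:big}, and let $\sigma:\Gamma\to{^LG}$ be a semi-simple $L$-homomorphism element-conjugate to $\eta\circ\sigma_\Pi$. Then $\sigma$ is $\hat G$-conjugate to $\eta\circ(a\cdot\sigma_\Pi)$ for a cocycle $a$ of $\tx{Gal}(E/K)$ in $Z(\hat H)$, whose class in $H^1(\tx{Gal}(E/K),\hat T)$ lies in $\mf{A}$. If that class is trivial, then $\sigma$ is $\hat G$-conjugate to $\eta\circ\sigma_\Pi$.
\end{lem}
\pf Regard $\mc{G}$ as a subgroup of $^LG$. The Zariski closure of the image of $(\eta\circ\sigma_\Pi,\sigma)$ consists of pairs whose semi-simple parts are $\hat G$-conjugate. The kernel of its projection to $\mc{G}$ is thus a normal unipotent subgroup of the reductive closure of the image of $\sigma$. So the kernel is trivial, and $\sigma=j\circ\eta\circ\sigma_\Pi$ for a homomorphism $j:\mc{G}\to{^LG}$ element-conjugate to the inclusion. After conjugation, $j$ fixes the generic element $t\in\mc{G}$.

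We first record a trace computation. Let $x\in\mc{G}$ normalize $\hat T$, and suppose $j(x)=yx$ with $y\in\hat T$. Let $\lambda\in\Lambda$ be fixed by $x$. Then $V_\lambda$ extends to the subgroup of $^LG$ generated by $\hat G$ and $x$. The equality of the traces of $t^kx$ and $t^kyx$ on $V_\lambda$ reads
\[ \sum_{x\mu=\mu}\mu(t)^k\,(\mu(y)-1)\,\tr(x|V_\lambda[\mu])=0\qquad(k\in\Z). \]
The numbers $\mu(t)$ are distinct, and $V_\lambda[\lambda]$ is a line. So $\lambda(y)=1$. By the choice of $\Lambda$, this means that $y\in(1-x)\hat T$.

If $x\in\mc{G}\cap\hat T$, then $j(x)$ commutes with $t$ and so lies in $\hat T$. The computation gives $j(x)=x$. Looking at the eigenvalues of $t$, we see that $j$ preserves each root space of $\hat H$. After a conjugation by $\hat T$ it fixes the simple root vectors. Then $j$ is the identity on $\mc{G}\cap\hat H=\hat H_\tx{der}(\mc{G}\cap\hat T)$.

For any $x\in\mc{G}$, the element $a(x)=j(x)x^{-1}$ of $\hat G$ centralizes this normal subgroup. It commutes with $t$ and with $\hat H_\tx{der}$, so it lies in $Z(\hat H)$. Thus $a$ is a cocycle of $\mc{G}/(\mc{G}\cap\hat H)=\tx{Gal}(E/K)$.

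Each element of this Galois group has a representative $x\in\mc{G}$ acting on $\hat T$ by $\sigma_H$. The computation gives $a(x)\in(1-x)\hat T$. So the class of $a$ lies in $\mf{A}$.

Finally, $\hat T/Z(\hat H)$ is dual to an induced torus and has connected Galois invariants. So $H^1$ of $Z(\hat H)$ injects into $H^1$ of $\hat T$, which gives the last claim.\qed

\subsection{A criterion}

A \emph{separating pair} is a matching pair $(f_{u'},f^H_{u'})$ at a place $u'\neq v,u,u_1$ with the following properties.
\begin{enumerate}
\item[(S1)] $f^H_{u'}$ has a non-zero stable orbital integral.
\item[(S2)] $z*f_{u'}$ and $z*f^H_{u'}$ match for all $z\in\mc{Z}(G_{u'})$.
\item[(S3)] If $\tr\tau(f^H_{u'})\neq0$, and $a$ is a cocycle in $Z(\hat H)$ representing a non-trivial element of $\mf{A}$, then the parameters $\eta\circ(a\phi_\tau)$ and $\eta\circ\phi_\tau$ are distinct.
\end{enumerate}

\begin{pro}\label{pro:crit}
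Suppose that $\mf{A}=0$, or that a separating pair exists. Then Theorem \ref{thm:op} holds for the localization of the global datum at $v$.
\end{pro}
\pf Let $(f,f^H)$ be an elliptic pair at $v$ and $z\in\mc{Z}(G_v)$. Consider a test datum for $v$ that contains the pairs of Lemma \ref{lem:big}, and the separating pair if $\mf{A}\neq0$. In the latter case replace $\mathbb{T}$ by $\mathbb{T}\otimes\mc{Z}(G_{u'})$, the new factor acting on the functions at $u'$. A class $c$ then also records the parameter at $u'$, and \eqref{eq:split} remains true by (S2).

By Lemma \ref{lem:comp}, it is enough to show $J_c(z*f)=J^H_c(z*f^H)$ for every class $c$. Call $c$ \emph{good} if it contains a cuspidal representation $\Pi$ on the side of $H$ with non-zero trace on each of $f^H_w$, $f^H_{w'}$ and, if present, $f^H_{u'}$.

Let $c$ be good. By Lemma \ref{lem:rig}, the homomorphism $\Gamma\to{^LG}$ attached to any representation of class $c$ is conjugate to some $\eta\circ(a\sigma_\Pi)$. The class of $a$ in $\mf{A}$ is trivial, either because $\mf{A}=0$ or by (S3). So all these homomorphisms are conjugate. By (P3), $z$ acts by the same scalar throughout the class $c$, on both sides. The desired equality follows from \eqref{eq:split}.

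Now suppose $c$ is not good. Then $J^H_c=0$. By \eqref{eq:split}, $J_c(g)=0$ for every $g$ supported on the elliptic set. We must show that $J_c(z*f)=0$.

The parameters at $v$ of the representations of class $c$ lie in one element-conjugacy class $\mf{P}$. So these representations have a common character on the split center of $G_v$, and it has finite order. Apply Section \ref{sec:orth} with a lattice in the kernel of this character, and put $e=\sum_{\phi\in\mf{P}}e_\phi$. For an elliptic function $g$, the value $J_c(g)$ depends only on $e\theta(g)$.

Consider all cuspidal representations on the side of $G$ that have the level prescribed by the test datum away from $v$, and whose parameter at $v$ is a twist of a member of $\mf{P}$ by an unramified character of $G(K_v)$. We put no bound on the level at $v$. We claim that their global parameters $\sigma$ form a finite set.

First, their characters on the connected center have bounded conductor and are trivial on $\Xi$, so they are finite in number. Hence only finitely many twists occur at $v$. Next, let $r$ be a faithful representation of $^LG$. The restriction of a local parameter to inertia is constant on each Bernstein component. So the local systems $r\circ\sigma$ have bounded ramification. By Deligne's finiteness theorem \cite{EK12}, there are only finitely many irreducible local systems of given rank and bounded ramification, up to twist by characters of the Galois group of the constant field. The Frobenius eigenvalues at $v$ leave finitely many such twists. Finally, $r\circ\sigma$ determines $\sigma$ up to finitely many conjugacy classes \cite{Vin96}. This proves the claim.

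Therefore there is a single $h\in\mathbb{T}$ that takes the value $1$ at $c$ and $0$ at the other classes of these representations. Let $g$ be an elliptic function with $\theta(g)=e\theta(g)$. Lift it to $G(K_v)$ by restricting to a fixed finite union of cosets of $G(K_v)^1$. Then $J_c(g)=J(g,h)$.

Expand $J(g,h)$ by Proposition \ref{pro:geom}. Only points $b$ that are elliptic at $v$ and lie over those cosets can contribute. At $v$ these lie in a compact set, so they range over a finite set independent of $g$. Hence there is a finite combination $\mu$ of evaluations at elliptic points such that
\[ J_c(g)=\overline{\mu(e\theta(g))} \]
for all elliptic functions $g$. This vanishes when $g$ is supported on the elliptic set. By Lemma \ref{lem:pos} it vanishes for all elliptic functions, and in particular for $z*f$.\qed

\section{Character identities}\label{sec:chid}

\subsection{Beginning of the proof: endoscopic tori}

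The group $\mf{A}$ can be non-zero even when $H$ is a torus. An example comes from the norm-one torus of a biquadratic extension. We remove it by enlarging both $G$ and the Galois group.

\begin{pro}\label{pro:tori}
Theorem \ref{thm:op} holds when $G$ is quasi-split and $H=T$ is a torus.
\end{pro}
\pf Let $Y=X^*(\hat T)$, and let $\Sigma_0$ be a finite quotient of $\Gamma_F$ through which the action on $Y$ factors. Let $Q\subset Y$ be the root lattice of $\hat G$, and $Y\to P$ the map to its weight lattice. Then $Y/Q$ is torsion-free, and $Q^{\Sigma_0}=0$ by ellipticity.

\underline{Step 1: A larger Galois group.} The element $s$ is regular and of finite order. So its image in the adjoint group is the exponential of an interior point of an alcove. The group $\Sigma_0$ acts by automorphisms of the extended Dynkin diagram that fix this point.

Since $Q^{\Sigma_0}=0$, the stabilizer in $\Sigma_0$ of each component of the diagram is transitive on its nodes. So every component is a cycle, and the point is the barycenter of the alcove. Let $B\subset\Omega_G$ be the product of the rotation groups of the cycles, and put $\Sigma=B\rtimes\Sigma_0$. This group acts on $P$ and $Q$ and fixes $s|_Q$. We claim that
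\begin{equation}\label{eq:sha}
\Sha(\Sigma,\tx{Hom}(P,\C^\times))=0.
\end{equation}

By Shapiro's lemma we may consider a single cycle, acted on by its rotation group or by its full dihedral group. The cyclic case is clear. The dihedral group is generated by two reflections $r_1,r_2$. The space $P\otimes\Q$ embeds in the permutation representation on the nodes, and every node is fixed by a reflection. So no non-zero vector is negated by both $r_1$ and $r_2$. Dually, the map
\[ \mc{T}\to(1-r_1)\mc{T}\times(1-r_2)\mc{T},\qquad \mc{T}=\tx{Hom}(P,\C^\times), \]
is onto. A cocycle that is trivial on $\langle r_1\rangle$ and on $\langle r_2\rangle$ therefore agrees with a coboundary on both generators. This proves \eqref{eq:sha}.

\underline{Step 2: A larger group.} The group $\Sigma$ acts on $Q$, but we need an action on the whole root datum that fixes $s$. We use repeatedly that $\tx{Ext}^1(M,R)=0$, over $\Sigma$ or over $\Sigma_0$, when $M$ is a lattice and $R$ is a free $\Z[\Sigma]$-module.

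Let $n$ be the order of $s$, and put
\[ L=\Z[\Sigma]+\Z\cdot\frac1n\sum_{\sigma\in\Sigma}\sigma. \]
Identify $L/\Z[\Sigma]$ with the group of $n$-th roots of unity. Lift $s|_Q$ to a $\Sigma$-map $Q\to L$. Lift $s$ to a $\Sigma_0$-map $Y\to L$. Their difference on $Q$ takes values in $\Z[\Sigma]$ and so extends to $Y$. We may thus assume that the second lift extends the first.

Next choose a $\Sigma$-embedding of $Q$ into a free $\Z[\Sigma]$-module, with torsion-free cokernel, and extend it to a $\Sigma_0$-map on $Y$. Add a similar $\Sigma_0$-embedding of $Y/Q$. This gives a free module $R$ and a $\Sigma_0$-embedding $Y\to R$ with torsion-free cokernel, which is $\Sigma$-equivariant on $Q$.

Put $Y'=P\oplus L\oplus R$, with $Y$ embedded diagonally. Take $Y'$ as the cocharacter lattice of a root datum. The coroots are the images of those of $G$, and the roots are pulled back from $P$. The resulting derived group is simply connected. The group $\Sigma$ acts on this root datum and fixes the character $s':Y'\to L\to\C^\times$, which extends $s$.

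Let $\hat T'=\tx{Hom}(Y',\C^\times)$. For every subgroup of $\Sigma$, the group $H^1$ with coefficients in $\tx{Hom}(R,\C^\times)$ vanishes. With coefficients in $\tx{Hom}(L,\C^\times)$ it equals $H^1$ with coefficients in the trivial module $\tx{Hom}(L/\Z[\Sigma],\C^\times)$, and $\Sha$ of a trivial module is zero. Together with \eqref{eq:sha} this gives $\Sha(\Sigma,\hat T')=0$.

\underline{Step 3: Globalization.} Apply Lemma \ref{lem:glob} to $\Gamma_F\to\Sigma_0\subset\Sigma$, with two places $v$ and $u$. We obtain a quasi-split $K$-group $G'$ and an endoscopic torus $(T',s')$ with $X_*(T')=Y'$. Global $\chi$-data of finite order give an $L$-embedding $\eta'$ \cite[\S2.6]{LS87}.

Condition (G1) holds because $Q^{\Sigma_0}=0$. Condition (G2) holds because $B$ acts trivially on $P/Q$. Since $\mf{A}=0$, any third place can serve as $u_1$. By Proposition \ref{pro:crit}, Theorem \ref{thm:op} holds for $(G'_v,T'_v)$.

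\underline{Step 4: Restriction.} We now write $G'$ and $T'$ for the localizations at $v$. The map $Y\to Y'$ embeds $G$ in $G'$ as a normal subgroup whose quotient is the torus $T'/T$. The embedding $\eta'$ induces an $L$-embedding for $(G,T)$. It differs from $\eta$ by a cocycle in $\hat T$. Such a change multiplies $\Delta$ by a character of $T(F)$ and twists the parameters of $T$ by the same character. So we may assume that it equals $\eta$.

The transfer factor for $(G',T')$ then restricts to that for $(G,T)$. An element of $G(F)_\tx{sr}$ has the same stable class in $G$ and in $G'$, and its $\kappa$-orbital integrals in the two groups are integrals over this one manifold. So, for suitable measures, the restriction of a matching pair to $G(F)$ and $T(F)$ is a matching pair.

Every elliptic pair $(f,f^T)$ is the restriction of an elliptic pair $(f',f^{T'})$. Indeed, extend both functions with regular elliptic support. The failure of matching is then a locally constant, compactly supported function on $T'(F)$ that vanishes on $T(F)$. It is removed by cutting both functions down to a small neighborhood of $1$ in $(T'/T)(F)$.

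Let $z\in\mc{Z}(G)$ and let $z'\in\mc{Z}(G')$ be its pull-back. By (P2), $z'$ acts on any smooth representation of $G'(F)$ as $z$ acts on its restriction. Restriction of functions is $G(F)$-equivariant, so $(z'*f')|_{G(F)}=z*f$. The same holds for the tori. Thus $z*f$ and $z*f^T$ match.\qed

\subsection{Construction of a separating pair}

We now prove Theorem \ref{thm:op} in general. Let $\Sigma_0$ be a finite quotient of $\Gamma_F$ from which the triple is inflated. Apply Lemma \ref{lem:glob} to $\Gamma_F\to\Sigma_0$, with four places $v,u,u_1,u'$. This gives an extension $E/K$, a quasi-split group $G^*$ over $K$, and a triple $(H,s,\eta)$. All four decomposition groups equal $\tx{Gal}(E/K)$, so (G2) and (G3) hold.

To globalize the inner twist, choose by Lemma \ref{lem:wa} a maximal torus $S\subset G^*$ coming from $H$ that is elliptic at $v$ and $u$. By Fact \ref{fct:pts} it transfers to the given inner form at $v$. So that inner twist comes from $H^1(K_v,S_\tx{ad})$. Since $S_\tx{ad}$ is anisotropic at $u$, the group $H^1(K,S_\tx{ad})$ maps onto $\bigoplus_{x\neq u}H^1(K_x,S_\tx{ad})$. We obtain an inner form $G$ which is the given group at $v$ and satisfies (G1).

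By Proposition \ref{pro:crit}, Theorem \ref{thm:op} follows from the next lemma.

\begin{lem}\label{lem:sep}
There is a separating pair at $u'$.
\end{lem}
\pf We work over $K_{u'}=F$, where $G$ is quasi-split. Let $F'/F$ be the completion of $E/K$.

Let $T$ be the maximally split maximal torus of $H$, and choose an admissible embedding $\iota_1:T\to G$. The centralizer $M$ of the split part of $\iota_1(T)$ is a quasi-split Levi subgroup with simply connected derived group. Choose a parabolic $MU$. Choose a Borel subgroup of $H$ containing $T$ such that $\iota_1^{-1}(M^+)\subset T^+$.

Let $\iota_1,\dots,\iota_k:T\to M$ represent, up to stable conjugacy in $M$, the admissible embeddings with $\iota_j^{-1}(M^+)\subset T^+$. The sets $\iota_j^{-1}(M^+)$ are disjoint unions of cosets of $T(F)^1$, and are disjoint from each other. Each $\iota_j$ makes $T$ an elliptic endoscopic group of $M$. Its $L$-embedding, followed by ${^LM}\to{^LG}$, is conjugate to $\eta|_{^LT}$. Its transfer factor is the restriction of $\Delta$.

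Let $\psi\in C_c^\infty(M^+)$ have vanishing non-elliptic orbital integrals, and suppose that it matches $\psi_j\in C_c^\infty(T(F))$ with respect to $\iota_j$ for every $j$. Put $\psi^T=\sum_j\psi_j$. Then
\begin{equation}\label{eq:desc}
f_\psi\text{ matches }f_{\psi^T}.
\end{equation}
Indeed, a point of $\mf{c}_H(F)$ whose image meets $M^+\cap M(F)_\tx{ell}$ is represented by a unique element of $T^+$, and this element lies in exactly one $\iota_j^{-1}(M^+)$. The conjugacy classes of its images in $G(F)$ correspond bijectively to those in $M(F)$. At all other points both sides vanish.

\emph{Choice of $\psi$.} Fix $b\in T(F)$ with $\iota_1(b)$ strongly regular in $M$. Choose a small compact open subgroup $T_1\subset T(F)$ such that the transfer factor for $(M,T,\iota_1)$ is constant along $T_1$-cosets at the finitely many preimages of the class of $\iota_1(b)$. Choose a compact open $T_2\subset T(F')$ that is stable under $\Omega_G$ and whose norms lie in $T_1$.

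There is a character $\chi$ of $T(F)$ such that $\chi\circ N_{F'/F}$, restricted to $T_2$, has trivial stabilizer in $\Omega_G$ and is non-trivial along every coroot. For each of these finitely many conditions asks $\chi$ to be non-trivial on some infinite compact subgroup of $T(F)$. And a group is not a finite union of subgroups of infinite index.

The $F$-rational Weyl conjugates of $\chi$ are distinct on $T_1$. So the lift of $\chi$ to $M$ does not vanish near $\iota_1(b)$. Hence there is a $\psi$, supported on $M(F)_\tx{ell}$ and in one coset of $M(F)^1$, whose transfer $\psi_1$ satisfies $\int\chi\psi_1\neq0$. We are free to translate $\psi$ by $A_M(F)$. This translates the $\psi_j$, up to scalars, and we may suppose that $\psi$ is supported in $M^+$.

\emph{Verification of (S2).} The Bernstein components of $G$ and $H$ on which $f_\psi$ and $f_{\psi^T}$ have non-zero traces lie in a finite set $\mf{X}$ that is independent of the translation. By Lemma \ref{lem:fin}, the image of $\mc{Z}(G)$ in $\C[\mf{X}]$ is generated as a $\mc{Z}_1(G)$-module by finitely many elements $z_i$.

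By Proposition \ref{pro:tori}, $z_i*\psi$ matches $z_i*\psi_j$ for all $i$ and $j$. By Section \ref{sec:orth}, we have $z_i*\psi\equiv\psi'_i$ for a function $\psi'_i$ that is supported on elements compact modulo $A_M(F)$ and has vanishing non-elliptic orbital integrals.

Now translate by a sufficiently contracting element of $A_M(F)$. Then all $\psi'_i$ are supported in $M^+$, and all $z_i*\psi_j$ in $T^+$. By \eqref{eq:casz} for $G$ and for $H$, and by \eqref{eq:desc}, the functions $z_i*f_\psi$ and $z_i*f_{\psi^T}$ match. By Proposition \ref{pro:one} at $u'$, it follows that $z*f_\psi$ and $z*f_{\psi^T}$ match for every $z\in\mc{Z}(G)$.

\emph{Verification of (S1) and (S3).} Choose $z_0\in\mc{Z}(G)$ equal to $1$ on those components of $\mf{X}$ where the parameter is conjugate on inertia to $\eta\circ\phi_\chi$, and equal to $0$ on the others. Put $f_{u'}=z_0*f_\psi$ and $f^H_{u'}=z_0*f_{\psi^T}$. This pair satisfies (S2).

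The trace of $f^H_{u'}$ in the principal series induced from an unramified twist $\chi'$ of $\chi$ is $\sum_j\int\chi'\psi_j$. The $\psi_j$ are supported on different cosets of $T(F)^1$, so this is non-zero for some $\chi'$. A principal series character is a stable distribution, which gives (S1).

Finally suppose $\tr\tau(f^H_{u'})\neq0$. By \eqref{eq:cas}, $\phi_\tau$ factors through $^LT$. By the choice of $z_0$ and $\chi$, the image under $\eta\circ\phi_\tau$ of the inertia group of $F'$ has centralizer $\hat T$ in $\hat G$. Let $a$ be a cocycle of $\tx{Gal}(F'/F)$ in $Z(\hat H)$. An element of $\hat G$ conjugating $\eta\circ(a\phi_\tau)$ to $\eta\circ\phi_\tau$ centralizes that image, so it lies in $\hat T$. Then $a$ is a coboundary in $\hat T$. Since $\tx{Gal}(F'/F)=\tx{Gal}(E/K)$, this gives (S3).\qed

\subsection{Completion of the proof of Theorem \ref{thm:main}}

We first reduce to the case where $G_\tx{der}$ is simply connected. Let $G_1\to G$ be a $z$-extension with kernel the induced torus $Z_1$. The triple pulls back to one for $G_1$, and so does the transfer factor \cite[\S4.4]{LS87}. Inflation of class functions therefore commutes with the lift.

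Distinct parameters for $G$ remain distinct for $G_1$. Indeed, an element of $\hat G_1$ conjugating one to the other has Galois-fixed image in $\hat Z_1$. As $\hat Z_1^{\Gamma_F}$ is connected, this element can be moved into $\hat G$ by $Z(\hat G_1)^{\Gamma_F}$. So Lemma \ref{lem:dense} and (P2) show that the theorem for $G_1$ implies the theorem for $G$. In the same way, the assertion about $H$ in part 1 reduces to a $z$-extension of $H$.

\emph{Part 1.} The assertion about $\mc{E}(G)$ is Lemma \ref{lem:dense}. For the other one, apply Theorem \ref{thm:op} to $H$, regarded as an endoscopic group of itself. Suppose $f$ is supported on the elliptic set and $\theta(f)$ is orthogonal to $\mc{E}(H)^\tx{st}$. Then $(f,0)$ is an elliptic pair. By \eqref{eq:zact}, each $e_{\phi^H}\theta(f)$ is again orthogonal to $\mc{E}(H)^\tx{st}$. These $\theta(f)$ are dense in the orthogonal complement of $\mc{E}(H)^\tx{st}$. So the self-adjoint operator $e_{\phi^H}$ preserves this complement, and hence also $\mc{E}(H)^\tx{st}$.

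\emph{Part 2.} Let $\theta^H\in\mc{E}(H)^\tx{st}_{\phi^H}$, and let $(f,f^H)$ be an elliptic pair. Choose $z\in\mc{Z}(G)$ equal to $1$ at $\phi$ and to $0$ at the finitely many other parameters occurring in $\theta(f)$. By Theorem \ref{thm:op}, \eqref{eq:zact} and \eqref{eq:adj},
\begin{align*}
(\Lift\theta^H,e_\phi\theta(f))&=(\Lift\theta^H,\theta(z*f))=(\theta^H,\theta(z*f^H))\\
&=(\theta^H,\theta(f^H))=(\Lift\theta^H,\theta(f)).
\end{align*}
The $\theta(f)$ are dense, so $\Lift\theta^H=e_\phi\Lift\theta^H$.

\emph{Part 3.} Ellipticity of a parameter is a condition on its invariants in $\hat{\mf{g}}$, so it depends only on the element-conjugacy class. By (P2), every representation of $G(F)$ or $H(F)$ on which $\mc{Z}_1(G)$ acts through $\phi$ is therefore supercuspidal. Among representations trivial on $\Xi$, these are isolated points of the Bernstein varieties.

Let $(f,f^H)$ be a regular pair, summed over $\Xi$. By Lemma \ref{lem:fin} and Nakayama's lemma, there is $z\in\mc{Z}_1(G)$ with $z(\phi)=1$ that vanishes at all other points of the components relevant to $f$ and $f^H$. Then $z*f$ and $z*f^H$ are elliptic functions. They match by Proposition \ref{pro:one}, applied to the global datum of the previous subsection.

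By part 2, on the elliptic set we have $\Lift\theta^H=\sum_{\Pi_G(\phi)}a_\pi\theta_\pi$ with $a_\pi=(\Lift\theta^H,\theta_\pi)$. Write $\Theta^H$ for the distribution attached to $\theta^H$. Then
\[ \Theta^H(f^H)=\Theta^H(z*f^H)=(\theta^H,\theta(z*f^H))=(\Lift\theta^H,\theta(z*f))=\sum_{\pi\in\Pi_G(\phi)}a_\pi\,\tr\pi(f). \]
The last sum is finite, because $f$ meets only finitely many Bernstein components.

Taking $f=0$ shows that $\theta^H$ is stable on the $G$-regular set, hence on $H(F)_\tx{sr}$ by local constancy. For general $f$, the Weyl integration formula identifies the left side with the value on $f$ of the distribution attached to $\Lift\theta^H$. This proves Theorem \ref{thm:main}.\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor:span}:} Since $G_\tx{der}$ is simply connected, every elliptic endoscopic datum extends to a triple \cite[Prop.~1]{Lan79}. An unramified twist makes its transfer factor invariant under $\Xi$. By Fourier inversion on the set of conjugacy classes in an elliptic stable class, the lifts from all these triples span a dense subspace of $\mc{E}(G)$. Apply $e_\phi$ and use parts 1 and 2 of Theorem \ref{thm:main}.

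If $\phi=\eta\circ\phi^H$, then $s$ centralizes $\phi$. So when the centralizer of $\phi$ is central, only the quasi-split inner form of $G$ occurs, and lifts from it are stable.\qed

\end{document}
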